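\documentclass[11pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,mathtools}
\usepackage[margin=20mm]{geometry}
\usepackage{microtype}
\usepackage[hidelinks]{hyperref}
\allowdisplaybreaks[2]

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\SSph}{\mathbb S}
\newcommand{\bI}{\mathbf I}
\newcommand{\bM}{\mathbf M}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cR}{\mathcal R}
\newcommand{\cW}{\mathcal W}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\cur}[1]{[\![#1]\!]}
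\DeclareMathOperator{\CAT}{CAT}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\Per}{Per}
\DeclareMathOperator{\Fill}{Fill}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\sn}{sn}
\DeclareMathOperator{\cs}{cs}
\DeclareMathOperator{\md}{md}

\title[Sharp isoperimetry under an upper curvature bound]
{The sharp isoperimetric inequality under an arbitrary upper curvature bound}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove the sharp isoperimetric inequality for integral cycles of every
positive dimension in complete $\CAT(\kappa)$ spaces, for every real
$\kappa$. Equality holds only for boundaries of isometrically embedded
balls of constant curvature $\kappa$. When $\kappa>0$ the cycle is assumed
to have less mass than a great sphere, and the existence of a filling is
part of the conclusion. This extends the generalised Cartan--Hadamard
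inequality to arbitrary codimension, singular spaces and positive curvature
bounds, and answers a question of Lytchak. The main step is a sharp lower
bound for the mass of a cycle of bounded mean curvature, which we obtain by
comparing subcritical Sobolev minimisers with explicit supersolutions.
\end{abstract}
\maketitle

\section{Introduction}
\label{sec:intro}

Let $(X,d)$ be a complete $\CAT(\kappa)$ space, $\kappa\in\R$. For
$\kappa\leq0$ the basic example is a Cartan--Hadamard manifold with
sectional curvature at most $\kappa$. We write $\bI_m(X)$ for the integral
$m$-currents of Ambrosio--Kirchheim \cite{AK} and $\bM$ for mass. The
filling volume of a cycle $T\in\bI_m(X)$ is
\[
 \Fill(T)=\inf\{\bM(S):S\in\bI_{m+1}(X),\ \partial S=T\}\in[0,\infty].
\]
Put $D_\kappa=\pi/\sqrt\kappa$ if $\kappa>0$ and $D_\kappa=\infty$
otherwise. Let $\sn$ solve $\sn''+\kappa\sn=0$ with $\sn(0)=0$ and
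$\sn'(0)=1$, and let $s_m=|\SSph^m|$. The closed ball $B^\kappa_R$ of radius
$R$ in the simply connected $(m+1)$-dimensional space form of curvature
$\kappa$ has perimeter and volume
\[
 P_\kappa(R)=s_m\sn^mR,\qquad V_\kappa(R)=s_m\int_0^R\sn^mt\dd t.
\]
The sharp isoperimetric comparison is the assertion that
\begin{equation}
 \Fill(T)\leq V_\kappa(R)\qquad\text{whenever }
 \bM(T)=P_\kappa(R),\quad 0<R<D_\kappa/2.
 \label{eq:main}
\end{equation}
For boundaries of domains in a Cartan--Hadamard manifold of dimension
$n=m+1$, this is the Cartan--Hadamard conjecture if $\kappa=0$, and its
generalised form if $\kappa<0$.

The conjecture was proved in dimensions two, three and four by Weil, Kleiner
and Croke \cite{Weil,Kleiner,Croke}, and up to dimension nine by Chen, Ghomi
and Wang \cite{CGW5,CGW9}. Wheeler \cite{Wheeler} obtained it in all
dimensions for manifolds whose curvature is tightly pinched about a slowly
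varying negative function. OpenAI \cite{OAIsmooth} then proved the
generalised conjecture. Agnoletto, Da Silva, Nardulli and Resende
\cite{ADNR} settled its equality case for all $\kappa\leq0$, and also treated
domains in Alexandrov spaces with two-sided curvature bounds.

In higher codimension, \eqref{eq:main} is due to Almgren \cite{Almgren} for
Euclidean space, and to Schulze \cite{Schulze} for two-dimensional cycles in
Cartan--Hadamard manifolds and $\kappa\leq0$. For closed curves it follows
from Reshetnyak's majorisation theorem \cite{Reshetnyak}. OpenAI
\cite{OAIfill} proved the case $\kappa=0$ for compactly supported cycles in
proper spaces. Lytchak \cite{Lytchak} removed both compactness assumptions
and characterised equality. He asks in \cite[Section~1.2]{Lytchak} whether
these results extend to $\kappa\neq0$. For positive curvature bounds,
Kloeckner and Kuperberg \cite{KK} have a sharp comparison for Riemannian
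domains with unique geodesics in dimensions two and four.

We answer Lytchak's question for both signs of $\kappa$.

\begin{theorem}
\label{thm:main}
Let $\kappa\in\R$, $m\geq1$, and let $X$ be a complete $\CAT(\kappa)$ space.
Let $T\in\bI_m(X)$ be a cycle with $\bM(T)=P_\kappa(R)$, where
$0<R<D_\kappa/2$. Then there is $S\in\bI_{m+1}(X)$ with
\[
 \partial S=T,\qquad \bM(S)\leq V_\kappa(R).
\]
Moreover, $\Fill(T)=V_\kappa(R)$ if and only if
$T=\iota_\#\partial\cur{B^\kappa_R}$ for an isometric embedding
$\iota\colon B^\kappa_R\to X$.
\end{theorem}

Here an isometric embedding is a distance-preserving map. If $\kappa\leq0$,
the theorem applies to every nonzero cycle. If $\kappa=1$, it applies when
$0<\bM(T)<s_m$. The example $X=\SSph^m$ shows that this range cannot be
enlarged, and round spheres are the only obstruction at its endpoint.

\begin{corollary}
\label{cor:endpoint}
Let $T$ be an integral $m$-cycle, $m\geq1$, in a complete $\CAT(1)$ space
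$X$, with $\bM(T)\leq s_m$. Then either $\Fill(T)<s_{m+1}/2$, or
$T=\iota_\#\cur{\SSph^m}$ for an isometric embedding
$\iota\colon\SSph^m\to X$. In particular, a cycle which does not bound has
mass at least $s_m$, with equality only for a round sphere.
\end{corollary}

In codimension one we obtain a spherical comparison in every dimension.

\begin{corollary}
\label{cor:spherical}
Let $(M^n,g)$, $n\geq2$, be a closed connected oriented Riemannian manifold
with $\sec_g\leq1$ and injectivity radius at least $\pi$. Let $E\subset M$
have finite perimeter, and suppose that $E$ and $M\setminus E$ both have at
least the volume of a ball of radius $R\leq\pi/2$ in $\SSph^n$. Then
\[
 \Per_g(E)\geq s_{n-1}\sin^{n-1}R.
\]
\end{corollary}

Some remarks on the scope of these results are in order.

\begin{remark}
\label{rem:CH}
Let $E$ have finite volume and perimeter in a Cartan--Hadamard manifold
$M^n$ with $\sec_g\leq\kappa\leq0$. Since $M$ has infinite volume, the
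constancy theorem shows that $\cur E$ is the only filling of
$\partial\cur E$ with finite mass. Theorem~\ref{thm:main} with $m=n-1$ is
therefore the generalised Cartan--Hadamard inequality, with its equality
case. In particular it contains \cite[Theorem~1.1]{Wheeler}, with no
hypothesis on the pinching or the variation of the curvature.
\end{remark}

\begin{remark}
The case $\kappa=0$ of Theorem~\ref{thm:main} is
\cite[Theorems~1.1 and~1.2]{Lytchak}; what is new is the case $\kappa\neq0$.
For $\kappa<0$ our bound is strictly smaller than the Euclidean one at every
positive mass. For instance, $V_{-1}(R)<P_{-1}(R)/m$, whereas the Euclidean
bound grows like $\bM(T)^{1+1/m}$.
\end{remark}

\begin{remark}
By Klingenberg's injectivity radius estimates \cite[Chapter~5]{CE},
Corollary~\ref{cor:spherical} applies to all closed simply connected
manifolds with $1/4<\sec_g\leq1$, and in even dimensions to those with
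$0<\sec_g\leq1$. Its hypotheses concern the ambient manifold, while those of
\cite{KK} concern the domain alone, so it does not supersede that result in
dimensions two and four.
\end{remark}

Let us describe the proof and its sources. As in Almgren's work, the filling
inequality is reduced to a mass bound for cycles of bounded mean curvature.
We make the reduction with Ekeland's principle, following Lytchak. The bound
we need is
\[
 \bM(T)\geq s_m(h^2+\kappa)^{-m/2}
\]
when the normalised mean curvature is at most $h$. For $\kappa=0$, the
method of \cite{OAIfill,Lytchak} is to vary the cycle radially, to weight its
chords by a Sobolev minimiser, and to estimate the mean square of the
weighted chords from both sides. The upper estimate comes from a family of
bubble-like test functions, and the lower one from the variance inequality.
We keep this scheme and modify it in two ways.

First, we replace half the squared distance by the kernel
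$f(x,y)=\int_0^{d(x,y)}\sn t\dd t$, truncated at distance $D_\kappa$. After
scaling to $h^2+\kappa=1$, and for $m\geq3$, the functions
$U=(f(\cdot,y)+c)^{1-m/2}$ satisfy
\[
 -\frac4{m(m-2)}\Delta U+U\geq(2c+\kappa c^2)U^{\frac{m+2}{m-2}}
\]
weakly on the cycle. For smooth hypersurfaces and $\kappa\leq0$ a
corresponding computation underlies the sharp Michael--Simon inequality of
\cite{OAIsmooth}; see \cite[Section~2]{ADNR}, and \cite{CM} for that
inequality in space forms. Optimising over $y$ and $c$ produces exactly the
quantity which occurs in the $\CAT(\kappa)$ variance inequality. The
curvature then cancels from the lower chord estimate, whatever its sign.

Second, we formulate the upper chord estimate as a reverse H\"older
inequality for positive supersolutions (Lemma~\ref{lem:reverse}). Its proof
is a differential inequality in the spirit of Bakry and Ledoux \cite{BL}. It
uses neither the distance nor the dimension, and so it holds for subcritical
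exponents. We may therefore approach the critical exponent from below, as
Yamabe \cite{Yamabe} did. This avoids the induction on $m$, the almost sharp
Sobolev inequality and the critical existence theory of
\cite{OAIfill,Lytchak}. It also requires no prior filling inequality, which
is useful when $\kappa>0$ and cycles need not bound.

Section~\ref{sec:prelim} collects background and proves the variance
inequality. In Section~\ref{sec:radial} we derive the consequences of a mean
curvature bound. The mass bound is proved in Section~\ref{sec:mass}, and its
equality case in Section~\ref{sec:rigidity}. Theorem~\ref{thm:main} and the
corollaries are deduced in Section~\ref{sec:proof}.

\section{Notation and preliminary estimates}
\label{sec:prelim}

We write $\omega_m$ for the volume of the Euclidean unit $m$-ball,
$B_t(y)$ for open balls in $X$, and $\Lip_b$ for bounded Lipschitz
functions. Put $\cs=\sn'$ and $\md t=\int_0^t\sn$, so that
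\[
 \cs=1-\kappa\md,\qquad \sn^2=2\md-\kappa\md^2,\qquad
 \cs^2+\kappa\sn^2=1.
\]
A triangle in the model plane with sides $r,r'$ and included angle
$\vartheta$ has third side $\ell$ given by
\begin{equation}
 \md\ell=\md(r-r')+\sn r\,\sn r'\,(1-\cos\vartheta).
 \label{eq:cosine}
\end{equation}
For $x,y\in X$ we set
\[
 r_y(x)=\min\{d(x,y),D_\kappa\},\qquad f(x,y)=f_y(x)=\md r_y(x).
\]

Our conventions for $\CAT(\kappa)$ spaces are those of \cite{BH}. Points at
distance less than $D_\kappa$ are joined by geodesics, and comparison holds
for triangles of perimeter less than $2D_\kappa$. The Euclidean cone over a
complete $\CAT(1)$ space is complete and $\CAT(0)$, and the completed space
of directions at a point of $X$ is $\CAT(1)$
\cite[Theorems~II.3.14 and~II.3.19]{BH}.

As usual, mass measures are concentrated on $\sigma$-compact sets. Let
$T\in\bI_m(X)$, with mass measure $\mu=\|T\|$. By \cite[Theorem~4.5]{AK},
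$T=\sum_i(\varphi_i)_\#\cur{\theta_i}$, where the maps
$\varphi_i\colon A_i\to X$ are bi-Lipschitz with disjoint images, the sets
$A_i\subset\R^m$ are compact, and the $\theta_i$ are integer-valued. Each
$\varphi_i$ has a metric differential almost everywhere \cite{Kirchheim},
and this norm comes from an inner product $g$. Indeed, for $\kappa\leq0$ the
$\CAT(0)$ quadrilateral inequality passes to the limit and gives the
parallelogram law. For $\kappa>0$ we rescale to $\kappa=1$ and use the cone
over $X$, whose metric agrees with $d$ on $X$ to first order. Consequently
\cite[Theorem~9.5]{AK}
\begin{equation}
 \mu=\sum_i(\varphi_i)_\#\bigl(|\theta_i|\sqrt{\det g}\dd z\bigr).
 \label{eq:massformula}
\end{equation}
Thus $\mu$ is $\cH^m$ on a rectifiable set, with a positive integer
multiplicity. The density theorem of \cite{Kirchheim} gives, for every Borel
set $A$,
\begin{equation}
 \liminf_{t\downarrow0}\frac{\mu(A\cap B_t(y))}{\omega_mt^m}\geq1
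 \qquad\text{for $\mu$-almost every }y\in A.
 \label{eq:density}
\end{equation}

A Lipschitz function $v$ has a gradient $\nabla v$ almost everywhere,
computed in the charts with respect to $g$. It obeys the product and chain
rules, and $|\nabla v|\leq\Lip v$. Suppose next that
$S=\sum_i(\psi_i)_\#\cur{\theta_i}$ for Lipschitz maps $\psi_i$, and that
almost everywhere
$d(\psi_i(z'),\psi_i(z))^2\leq\tilde g_z(z'-z)+o(|z'-z|^2)$ for measurable
nonnegative quadratic forms $\tilde g_z$. Hadamard's determinant inequality
and the definition of mass give
\begin{equation}
 \bM(S)\leq\sum_i\int|\theta_i|\sqrt{\det\tilde g}\dd z.
 \label{eq:majorant}
\end{equation}
A detailed account of these facts is in \cite[Section~2]{OAIfill}.

We shall use \eqref{eq:density} in the following form.

\begin{lemma}
\label{lem:concentration}
Put $a_m=2^{1+m/2}\omega_m$. If $u\geq0$ is $\mu$-integrable, then for
$\mu$-almost every $y$
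\[
 \liminf_{c\downarrow0}\,(2c+\kappa c^2)\int u\,(f_y+c)^{-1-m/2}\dd\mu
 \geq a_mu(y).
\]
\end{lemma}

\begin{proof}
Apply \eqref{eq:density} to the sets $\{u>t\}$ with $t$ rational. Since
$\md r\sim r^2/2$, for almost every $y$ we have
$\int_{\{f_y<s\}}u\dd\mu\geq(u(y)-o(1))\omega_m(2s)^{m/2}$ as
$s\downarrow0$. The claim follows from the layer-cake formula, because
\[
 c\int_0^\infty\Bigl(1+\frac m2\Bigr)s^{m/2}(s+c)^{-2-m/2}\dd s=1
\]
and this integral concentrates at $s=0$ as $c\downarrow0$.
\end{proof}

The next lemma is the curved form of the familiar variance inequality. For
$\kappa>0$ it places no restriction on the diameter of the support.

\begin{lemma}
\label{lem:variance}
Let $\nu$ be a Radon probability measure on $X$, with bounded support if
$\kappa\leq0$. Put $\Phi(z)=\int f_z\dd\nu$ and $\beta=\inf_X\Phi$. If
$\kappa\beta<1$, then $\Phi$ attains its infimum and
\begin{equation}
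 \int\Phi\dd\nu\geq2\beta-\kappa\beta^2.
 \label{eq:variance}
\end{equation}
\end{lemma}

\begin{proof}
It suffices to find $o\in X$ with $\Phi(o)=\beta$ and
\begin{equation}
 \Phi(z)\geq\beta+(1-\kappa\beta)f(o,z)\qquad(z\in X),
 \label{eq:growth}
\end{equation}
since integration in $z$ then gives \eqref{eq:variance}.

Let $\kappa\leq0$. Along unit-speed geodesics, triangle comparison gives
$f_x''+\kappa f_x\geq1$ in the sense of distributions, and hence
$\Phi''+\kappa\Phi\geq1$. In particular $\Phi''\geq1$, so minimising
sequences are Cauchy and there is a minimiser $o$. Along a geodesic from
$o$ we have $\Phi'(0+)\geq0$. Comparison with the solution
$\beta+(1-\kappa\beta)\md t$ of the corresponding equation proves
\eqref{eq:growth}.

If $\kappa>0$, rescale to $\kappa=1$ and regard $X$ as the unit sphere of
its cone. The mean squared distance from the cone point $tz$ to $\nu$ is
\[
 W(tz)=1+t^2-2t(1-\Phi(z)).
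\]
By the case $\kappa=0$, $W$ has a minimiser and exceeds its minimum by at
least the squared distance to that point. As $\beta<1$, the minimiser is
$t_0o$ with $t_0=1-\beta$ and $\Phi(o)=\beta$. Therefore
\[
 2\Phi(z)=W(z)\geq(1-t_0^2)+\bigl(1+t_0^2-2t_0(1-f(o,z))\bigr),
\]
which is \eqref{eq:growth}.
\end{proof}

\section{Bounded mean curvature and radial estimates}
\label{sec:radial}

We express a bound for the mean curvature by comparing the mass lost in a
deformation with the mass swept out. The normalisation is such that the
Euclidean unit sphere has $h=1$.

\begin{definition}
\label{def:mean}
Let $h\geq0$. A cycle $T\in\bI_m(X)$ has \emph{mean curvature at most $h$}
if for every $h'>h$ there is $\delta>0$ such that
\[
 \bM(T)-\bM(T+\partial S)\leq mh'\,\bM(S)
\]
for all $S\in\bI_{m+1}(X)$ with $\bM(S)<\delta$.
\end{definition}

Until the end of Section~\ref{sec:rigidity}, $T$ is a nonzero cycle with
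mean curvature at most $h$. We write $\mu=\|T\|$, $K=\spt\mu$ and
\begin{equation}
 \eta_y=\sn(r_y)\sqrt{1-|\nabla r_y|^2},\qquad\text{so that}\qquad
 \eta_y^2=2f_y-\kappa f_y^2-|\nabla f_y|^2.
 \label{eq:eta}
\end{equation}
For $\kappa=0$ the following is the radial inequality of
\cite{OAIfill,Lytchak}.

\begin{proposition}
\label{prop:radial}
The kernel $f$ is bounded on $K\times K$, and $f_y\in\Lip_b(K)$ for every
$y\in X$. For every $y\in X$ and every nonnegative $\phi\in\Lip_b(K)$,
\begin{equation}
 \Lambda_y(\phi):=\int\Bigl(m(h\eta_y-1+\kappa f_y)\phi
 -\langle\nabla f_y,\nabla\phi\rangle\Bigr)\dd\mu\geq0.
 \label{eq:radial}
\end{equation}
\end{proposition}

\begin{proof}
Write $r=r_y$. Suppose first that $0\leq\phi\in\Lip_b(X)$ vanishes outside
$B_\rho(y)$, with $\rho<D_\kappa$. By slicing
\cite[Theorems~5.6 and~5.7]{AK}, there is $\rho'\in(\rho,D_\kappa)$ such
that $T_1=T\llcorner\{r\leq\rho'\}$ is integral, with boundary supported in
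$\{r=\rho'\}$. For small $t\geq0$ and $r(x)\leq\rho'$, let $H(t,x)$ be the
point of the segment $[y,x]$ at distance $\tilde r$ from $y$, where
\[
 \tilde r=r-t\phi\sn r.\qquad\text{Put}\qquad
 \lambda=\frac{\sn\tilde r}{\sn r}=1-t\phi\cs r+O(t^2),
\]
extended continuously to $r=0$. Let primes denote values at a second point
$(t',x')$ with $d(x,x')<2(D_\kappa-\rho')$. Comparison in the triangle
$yxx'$ and two applications of \eqref{eq:cosine} give
\begin{equation}
 \md d(H,H')\leq\md(\tilde r-\tilde r')
 +\lambda\lambda'\bigl(\md d(x,x')-\md(r-r')\bigr).
 \label{eq:homotopy}
\end{equation}
As $H$ has bounded image, it follows that $H$ is Lipschitz. It is stationary
near $\spt\partial T_1$. The homotopy formula \cite[Theorem~3.2]{Wenger}
therefore shows that $S_t=H_\#(\cur{0,t}\times T_1)$ is integral, with
\[
 T+\partial S_t=(T-T_1)+H(t,\cdot)_\#T_1.
\]

By \eqref{eq:homotopy}, we may apply \eqref{eq:majorant} to both $H$ and
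$H(t,\cdot)$ with the form
\[
 \tilde g=(\mathrm d\tilde r)^2+\lambda^2\bigl(g-(\mathrm dr)^2\bigr).
\]
In the $m+1$ variables $(t,z)$, the time direction occurs only in the first
term, and the determinant is
$(\phi\sn r)^2\lambda^{2m}(1-|\nabla r|^2)\det g$. For fixed $t$, the
determinant in the $m$ chart variables satisfies
\begin{align*}
 \sqrt{\det\tilde g/\det g}
 &=1-t\langle\nabla r,\nabla(\phi\sn r)\rangle
     -t\phi\cs r\,(m-|\nabla r|^2)+O(t^2)\\
 &=1-t\bigl(\langle\nabla f_y,\nabla\phi\rangle+m\phi\cs r\bigr)+O(t^2),
\end{align*}
with a uniform remainder. Hence
\begin{align*}
 \bM(S_t)&\leq t\int\phi\,\eta_y\dd\mu+O(t^2),\\
 \bM(T)-\bM(T+\partial S_t)&\geq
 t\int\bigl(\langle\nabla f_y,\nabla\phi\rangle+m\phi\cs r\bigr)\dd\mu
 -O(t^2).
\end{align*}
Insert these in Definition~\ref{def:mean}, divide by $t$, and let
$t\downarrow0$ and $h'\downarrow h$. This proves \eqref{eq:radial} for such
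$\phi$.

Let $\kappa\leq0$. All the remaining assertions follow once $K$ is known to
be bounded, and this is the usual monotonicity argument. Fix a smooth
nonincreasing function $\chi$, equal to one on $[0,1/2]$ and to zero on
$[1,\infty)$. Put $v(t)=\int\chi(r/t)\dd\mu$ and take
$\phi=\chi(r/t)\,r/\sn r$. Since $r\cs r\geq\sn r$ and $|\nabla r|\leq1$,
\eqref{eq:radial} gives $mv\leq tv'+mhtv$. Thus
$\mathrm e^{mht}t^{-m}v(t)$ is nondecreasing. By \eqref{eq:density},
$\mu(B_1(y))\geq2^{-m}\mathrm e^{-mh}\omega_m$ for almost every $y$. Since
$\mu$ is finite, $K$ is bounded.

Let $\kappa>0$. Then $f$ is bounded and Lipschitz on $X\times X$. Given
$\phi$, extend it to $X$ and multiply it by a function of $r$ which falls
linearly from one to zero on
$[D_\kappa-2\varepsilon,D_\kappa-\varepsilon]$. On this interval
$\sn r\leq2\varepsilon$. The derivative of the cutoff therefore contributes
at most $2\|\phi\|_\infty\,\mu\{D_\kappa-2\varepsilon\leq r<D_\kappa\}$,
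which tends to zero. So the integral in \eqref{eq:radial} over
$\{r<D_\kappa\}$ is nonnegative. On $\{r=D_\kappa\}$ we have $\eta_y=0$,
$\nabla f_y=0$ and $\kappa f_y=2$, and the integrand is $m\phi\geq0$.
\end{proof}

We next complete a square. This brings out the combination $h^2+\kappa$,
which is the intrinsic curvature of the model sphere.

\begin{lemma}
\label{lem:square}
Let $y\in X$, $c>0$, $F=f_y+c$ and $\psi\in\Lip_b(K)$. Then
\begin{multline}
 \frac2m\Lambda_y(\psi F^{-m/2})
 +\int\frac{2c+\kappa c^2+(\eta_y-hF)^2}{F^{1+m/2}}\,\psi\dd\mu\\
 =\int\Bigl((h^2+\kappa)F^{1-m/2}\psi
 -\frac2mF^{-m/2}\langle\nabla F,\nabla\psi\rangle\Bigr)\dd\mu.
 \label{eq:square}
\end{multline}
In particular $h^2+\kappa>0$, and for $\mu$-almost every $y$
\begin{equation}
 (h^2+\kappa)\int f_y^{1-m/2}\dd\mu\geq a_m+\cD_y,\qquad
 \cD_y:=\int\frac{(\eta_y-hf_y)^2}{f_y^{1+m/2}}\dd\mu.
 \label{eq:defect}
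\end{equation}
\end{lemma}

\begin{proof}
By \eqref{eq:eta},
\[
 2F(h\eta_y-1+\kappa f_y)+|\nabla f_y|^2
 =(h^2+\kappa)F^2-2c-\kappa c^2-(\eta_y-hF)^2.
\]
Multiplying by $\psi F^{-1-m/2}$ and integrating gives \eqref{eq:square}.
Now take $\psi=1$ and use \eqref{eq:radial}. For small $c$ the left-hand side
is positive, so $h^2+\kappa>0$. As $c\downarrow0$,
Lemma~\ref{lem:concentration} and Fatou's lemma give \eqref{eq:defect}.
\end{proof}

\section{Subcritical minimisers and the sharp mass bound}
\label{sec:mass}

Multiplying the metric by $t>0$ replaces $(h,\kappa)$ by
$(h/t,\kappa/t^2)$. In this section and the next we may therefore assume
that
\begin{equation}
 h^2+\kappa=1.
 \label{eq:normalised}
\end{equation}
Our aim is the bound $\bM(T)\geq s_m$ of Proposition~\ref{prop:mass}. The
cases $m=1,2$ are treated directly in its proof, and until then we assume
$m\geq3$. Put
\[
 \cE(u,v)=\int\Bigl(\frac4{m(m-2)}\langle\nabla u,\nabla v\rangle
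 +uv\Bigr)\dd\mu,\qquad \cE(u)=\cE(u,u),
\]
and let $\cW$ be the completion of $\Lip_b(K)$ in this inner product.

The natural map $\cW\to L^2(\mu)$ is injective. To check this, suppose that
$v_j\to0$ and $\mathrm dv_j\to\xi$ in $L^2$. Since $\partial T=0$,
\[
 T(p_1,v_j,p_2,\ldots,p_m)=-T(v_j,p_1,\ldots,p_m)\longrightarrow0
\]
for all $p_1,\ldots,p_m\in\Lip_b(X)$. As $p_1$ is arbitrary,
$\xi\wedge\mathrm dp_2\wedge\dots\wedge\mathrm dp_m=0$ almost everywhere.
Choosing $p_2,\ldots,p_m$ among Lipschitz extensions of the coordinates of
$\varphi_i^{-1}$ gives $\xi=0$.

By approximation, $\cW$ is stable under multiplication by $\Lip_b(K)$ and
under composition with $C^1$ functions of bounded derivative, with the usual
rules for gradients. Also $|u|\in\cW$ and $\cE(|u|)\leq\cE(u)$ for
$u\in\cW$, and each nonnegative element is a weak limit of nonnegative
Lipschitz functions. Put
\[
 U_{y,c}=(f_y+c)^{1-m/2},\qquad G_y=f_y^{1-m/2}.
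\]
The right-hand side of \eqref{eq:square} is $\cE(U_{y,c},\psi)$. Hence, for
all $y\in X$ and $c>0$,
\begin{equation}
 \cE(U_{y,c},\psi)\geq(2c+\kappa c^2)\int(f_y+c)^{-1-m/2}\psi\dd\mu
 \qquad(0\leq\psi\in\cW).
 \label{eq:super}
\end{equation}
We first show that this bounds the Green function of $\cE$ and supplies the
compactness we need.

\begin{lemma}
\label{lem:green}
Suppose that $0\leq u\in\cW$, $0\leq w\in L^1(\mu)$, and
$\cE(u,v)=\int wv\dd\mu$ for all $v\in\Lip_b(K)$. Then
\begin{equation}
 a_mu(y)\leq\int G_yw\dd\mu\qquad\text{for $\mu$-almost every }y.
 \label{eq:green}
\end{equation}
Moreover, $\cW$ embeds compactly in $L^q(\mu)$ for $2\leq q<2m/(m-2)$.
\end{lemma}

\begin{proof}
We have $\int G_yw\dd\mu\geq\int U_{y,c}w\dd\mu=\cE(U_{y,c},u)$. So
\eqref{eq:green} follows from \eqref{eq:super} and
Lemma~\ref{lem:concentration}.

Next we bound $G_y$ uniformly in $y$. Put $j(c)=\int U_{y,c}\dd\mu$. Taking
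$\psi=1$ in \eqref{eq:super}, we find for $|\kappa|c\leq1$ that
\begin{equation}
 \frac{4c\,j''(c)}{m(m-2)}=c\int(f_y+c)^{-1-m/2}\dd\mu\leq j(c).
 \label{eq:j}
\end{equation}
Fix $c_0>0$ with $|\kappa|c_0\leq1$ and $m(m-2)c_0\leq2$. Since $j$ is
decreasing, Taylor's formula gives, for $0<c\leq c_0$,
\[
 j(c)=j(c_0)-(c_0-c)j'(c_0)+\int_c^{c_0}(t-c)j''(t)\dd t
 \leq\frac m2c_0^{1-m/2}\bM(T)+\frac12j(c).
\]
Thus $j$ is bounded independently of $c$ and $y$. Then \eqref{eq:j} yields
$\mu\{f_y\leq c\}\leq Cc^{m/2}$, and consequently
$\sup_y\|G_y\|_p<\infty$ for $1\leq p<m/(m-2)$.

Let $J\colon\cW\to L^2$ be the inclusion and put $\cR=JJ^*$. For $w\in L^2$,
the function $\cR w$ is the unique minimiser of $\cE(v)-2\int wv\dd\mu$.
Comparing it with its absolute value shows that $\cR w\geq0$ if $w\geq0$.
By \eqref{eq:green}, $a_m|\cR w(y)|\leq\int G_y|w|\dd\mu$ for every
$w\in L^2$. The kernel is symmetric, so Young's inequality for integral
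operators gives
\begin{equation}
 \|\cR w\|_{p_2}\leq C\|w\|_{p_1}\qquad\text{if }
 1\leq p_1\leq p_2\leq\infty,\quad\frac1{p_1}-\frac1{p_2}<\frac2m.
 \label{eq:young}
\end{equation}
This applies to $p_2=q$ and the conjugate exponent $p_1=q'$. Hence
\[
 \Bigl(\int wv\dd\mu\Bigr)^2\leq\cE(v)\int w\,\cR w\dd\mu
 \leq C\,\cE(v)\|w\|_{q'}^2,
\]
and by duality $\cW$ embeds continuously in $L^q$. By \eqref{eq:young}, some
power of $\cR$ is bounded from $L^2$ to $L^\infty$. As $\mu$ is finite, that
power is a Hilbert--Schmidt operator on $L^2$. The self-adjoint operator
$\cR$ is therefore compact, and so is $J$. Interpolation between $L^2$ and
a larger subcritical exponent completes the proof.
\end{proof}

Put $\alpha_*=2/(m-2)$. For $0<\alpha\leq\alpha_*$ let
\[
 q=2+2\alpha,\qquad Q_\alpha=\inf\{\cE(v):v\in\cW,\ \|v\|_q=1\}.
\]
By an \emph{$\alpha$-minimiser} we mean a function $0\leq u\in\cW$ with
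$\|u\|_q=1$ and $\cE(u)=Q_\alpha$. Lemma~\ref{lem:green} provides one
whenever $\alpha<\alpha_*$. An $\alpha$-minimiser satisfies
\begin{equation}
 \cE(u,v)=Q_\alpha\int u^{q-1}v\dd\mu\qquad(v\in\cW),
 \label{eq:EL}
\end{equation}
and defines a probability measure $\sigma=u^q\mu$. We also set
\[
 b_\alpha=\int_0^\infty(1+s^\alpha)^{-2-2/\alpha}\dd s
 =\frac{\Gamma(1+1/\alpha)\Gamma(2+1/\alpha)}{\Gamma(2+2/\alpha)}.
\]
Since $s_m=2^m\pi^{m/2}\Gamma(m/2)/\Gamma(m)$, we have
\begin{equation}
 a_mb_{\alpha_*}=2^{-1/\alpha_*}s_m.
 \label{eq:constants}
\end{equation}

\begin{lemma}
\label{lem:reverse}
Let $u$ be an $\alpha$-minimiser. Let $U\in\Lip_b(K)$ satisfy $\inf U>0$ and
$\cE(U,\psi)\geq0$ for all $0\leq\psi\in\cW$. Then
\begin{equation}
 2\int\Bigl(\frac uU\Bigr)^\alpha\dd\sigma
 \leq\Bigl(b_\alpha\int\frac Uu\dd\sigma\Bigr)^{-\alpha}.
 \label{eq:reverse}
\end{equation}
\end{lemma}

\begin{proof}
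For $s\geq0$ put
\[
 \chi(s)=s(1+s^\alpha)^{-1/\alpha},\qquad
 \zeta(s)=\int_0^s\chi'(t)^2\dd t.
\]
Then $\zeta'(s)=(1+s^\alpha)^{-2-2/\alpha}=(\chi(s)/s)^q$, and
$s\zeta(s)\geq\chi(s)^2$ by Cauchy--Schwarz. The functions $\chi$, $\zeta$
and $s\zeta-\chi^2$ are $C^1$ with bounded derivatives. Let $\tau=u/U\in\cW$
and $t>0$, and evaluate $\chi$ and $\zeta$ at $t\tau$. The pointwise identity
\begin{equation}
 \langle\nabla(Uv_1),\nabla(Uv_2)\rangle
 =U^2\langle\nabla v_1,\nabla v_2\rangle
 +\langle\nabla U,\nabla(Uv_1v_2)\rangle
 \label{eq:groundstate}
\end{equation}
and the relation $\zeta'=(\chi')^2$ give
\[
 \cE(tu,U\zeta)-\cE(U\chi)=\cE\bigl(U,U(t\tau\zeta-\chi^2)\bigr)\geq0.
\]
Define $Y(t)=\int\tau^{-1}\zeta(t\tau)\dd\sigma>0$. By \eqref{eq:EL},
$\cE(tu,U\zeta)=tQ_\alpha Y(t)$. On the other hand,
\[
 \|U\chi\|_q^q=t^q\int\zeta'(t\tau)\dd\sigma=t^qY'(t).
\]
The inequality $\cE(U\chi)\geq Q_\alpha\|U\chi\|_q^2$ therefore implies
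$Y'\leq(Y/t)^{1+\alpha}$. In other words, $Y^{-\alpha}-t^{-\alpha}$ is
nondecreasing.

As $t\to\infty$, this function tends to the right-hand side of
\eqref{eq:reverse}. To estimate it near zero, use the convexity of
$s\mapsto s^{-\alpha}$ to write
\[
 Y^{-\alpha}-t^{-\alpha}\geq\alpha t^{-\alpha}\Bigl(1-\frac Yt\Bigr)
 =\int\alpha t^{-\alpha}\Bigl(1-\frac{\zeta(t\tau)}{t\tau}\Bigr)\dd\sigma.
\]
The last integrand is nonnegative. It tends to $2\tau^\alpha$ as
$t\downarrow0$, since $\zeta(s)/s=1-(2/\alpha)s^\alpha+o(s^\alpha)$.
Fatou's lemma now gives \eqref{eq:reverse}.
\end{proof}

We turn to the lower estimate, in which $\kappa$ cancels.

\begin{lemma}
\label{lem:lower}
Every $\alpha$-minimiser $u$ satisfies
\begin{equation}
 Q_\alpha\iint u(x)^\alpha u(y)^\alpha f(x,y)\dd\sigma(x)\dd\sigma(y)\geq1.
 \label{eq:lower}
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{eq:super}, Lemma~\ref{lem:reverse} applies to $U_{y,c}$ for small
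$c$. It shows that $a=\int u^\alpha\dd\sigma$ is finite. Let
$\nu=a^{-1}u^\alpha\sigma$, and define $\Phi$ and $\beta$ as in
Lemma~\ref{lem:variance}. We must prove that
$Q_\alpha a^2\int\Phi\dd\nu\geq1$.

Let $z\in X$, $c>0$ and $U=U_{z,c}$. For $v\in\Lip_b(K)$,
\eqref{eq:groundstate} and \eqref{eq:super} give
\[
 \cE(v)\geq\cE(U,v^2/U)\geq(2c+\kappa c^2)\int v^2(f_z+c)^{-2}\dd\mu.
\]
The inequality between the outer terms extends to $v=u$ by density. By
Jensen's inequality,
\[
 \int u^2(f_z+c)^{-2}\dd\mu=\int\bigl(u^\alpha(f_z+c)\bigr)^{-2}\dd\sigma
 \geq a^{-2}(\Phi(z)+c)^{-2}.
\]
Taking the infimum over $z$, we obtain
\begin{equation}
 2c+\kappa c^2\leq Q_\alpha a^2(\beta+c)^2\qquad\text{for all }c>0.
 \label{eq:allc}
\end{equation}
In particular $\beta>0$. If $\kappa\beta<1$, choose
$c=\beta/(1-\kappa\beta)$. Then \eqref{eq:allc} becomes
$1\leq Q_\alpha a^2(2\beta-\kappa\beta^2)$, and \eqref{eq:variance} finishes
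the proof. If $\kappa\beta\geq1$, let $c\to\infty$ to get
$Q_\alpha a^2\geq\kappa$, and use $\int\Phi\dd\nu\geq\beta\geq1/\kappa$.
\end{proof}

Together the two estimates give the sharp Sobolev inequality on $T$.

\begin{corollary}
\label{cor:sobolev}
Every $v\in\cW$ satisfies $\cE(v)\geq s_m^{2/m}\|v\|_{2m/(m-2)}^2$.
\end{corollary}

\begin{proof}
Let $u$ be an $\alpha$-minimiser with $\alpha<\alpha_*$. By \eqref{eq:EL}
and \eqref{eq:green}, for almost every $y$,
\[
 \lim_{c\downarrow0}\int\frac{U_{y,c}}u\dd\sigma
 =\int G_yu^{q-1}\dd\mu\geq\frac{a_mu(y)}{Q_\alpha}.
\]
Apply Lemma~\ref{lem:reverse} to $U_{y,c}$ and let $c\downarrow0$. This
gives
\[
 2u(y)^\alpha\int u^\alpha f_y^{\alpha/\alpha_*}\dd\sigma
 \leq\Bigl(\frac{Q_\alpha}{a_mb_\alpha}\Bigr)^\alpha.
\]
Let $L=\sup_{K\times K}f$, so that
$f\leq L^{1-\alpha/\alpha_*}f^{\alpha/\alpha_*}$. Integrating in $y$ and
using \eqref{eq:lower}, we find
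\[
 Q_\alpha^{1+\alpha}\geq2(a_mb_\alpha)^\alpha L^{\alpha/\alpha_*-1}.
\]
By \eqref{eq:constants}, the right-hand side tends to $s_m^{\alpha_*}$ as
$\alpha\uparrow\alpha_*$. Since $\alpha_*/(1+\alpha_*)=2/m$, we have
$\liminf Q_\alpha\geq s_m^{2/m}$. Now pass to the limit in
$\cE(v)\geq Q_\alpha\|v\|_{2+2\alpha}^2$.
\end{proof}

We can now prove the mass bound in every dimension. We record at the same
time the information needed for its equality case.

\begin{proposition}
\label{prop:mass}
Let $m\geq1$ and assume \eqref{eq:normalised}. Then $\bM(T)\geq s_m$. If
equality holds, then for $\mu$-almost every $y$
\begin{equation}
 |\nabla f_y|^2=2f_y-f_y^2\quad\mu\text{-almost everywhere},
 \qquad\text{and}\qquad\int f_y\dd\mu\leq s_m.
 \label{eq:equality}
\end{equation}
\end{proposition}

\begin{proof}
By \eqref{eq:eta} and \eqref{eq:normalised}, the first condition in
\eqref{eq:equality} is equivalent to $\eta_y=hf_y$ almost everywhere, that
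is, to $\cD_y=0$.

Let $m\geq3$. Corollary~\ref{cor:sobolev} with $v=1$ gives $\bM(T)\geq s_m$.
If equality holds, then $Q_{\alpha_*}=s_m^{2/m}$, and the constant
$s_m^{-1/q}$ is an $\alpha_*$-minimiser with $\sigma=\mu/s_m$. Apply
Lemma~\ref{lem:reverse} to $U_{y,c}$, let $c\downarrow0$, and use
\eqref{eq:defect} and \eqref{eq:constants}. For almost every $y$ we obtain
\[
 \int f_y\dd\sigma\leq(1+\cD_y/a_m)^{-\alpha_*}\leq1.
\]
By Lemma~\ref{lem:lower}, the $\sigma$-average of the left-hand side is at
least one. So $\cD_y=0$ almost everywhere, and \eqref{eq:equality} holds.

Let $m=2$, so that $a_2=4\pi=s_2$. Here we adapt the argument of
\cite{Schulze,OAIfill}. Since $\Lambda_y$ is a positive linear functional,
$\Lambda_y(F^{-1})\geq\Lambda_y(1)/\sup_KF$. Keeping this term in the proof
of \eqref{eq:defect} gives
\[
 \bM(T)\geq4\pi+\cD_y+\frac{\Lambda_y(1)}{\sup_Kf_y}\geq4\pi
\]
for almost every $y$. In the case of equality $\cD_y=0$, and then
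$0=\Lambda_y(1)=2\int(f_y-1)\dd\mu$.

Let $m=1$. By \cite{BDP}, an integral $1$-cycle in a complete metric space
is a finite or countable sum of currents of simple closed Lipschitz curves,
whose masses add up to the total mass. Each summand $T'$ satisfies
$\bM(T')-\bM(T'+\partial S)\leq\bM(T)-\bM(T+\partial S)$, and so has mean
curvature at most $h$. It is therefore enough to treat a single curve of
length $L\leq2\pi$. Parametrise it by arclength $t\in\R/L\mathbb Z$,
starting from any of its points $y$. The deformation in
Proposition~\ref{prop:radial} can be applied to the parametrised curve.
Thus \eqref{eq:radial} and \eqref{eq:square} hold for test functions which
are periodic and Lipschitz in $t$.

Take $\psi(t)=\cos(t/2-L/4)$ on $[0,L]$, which is positive in the interior.
As $4\psi''+\psi=0$, the right-hand side of \eqref{eq:square} is
\[
 \int_0^L\bigl(\sqrt F\,\psi-4(\sqrt F)'\psi'\bigr)\dd t
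 =4\sqrt c\,\sin(L/4).
\]
The conclusion of Lemma~\ref{lem:concentration} holds for $\psi$ at $y$,
since $\psi$ is continuous and $\mu(B_t(y))\geq2t$ for small $t$. Letting
$c\downarrow0$ gives
\[
 a_1\cos(L/4)+\int_0^L\psi f_y^{-3/2}(\eta_y-hf_y)^2\dd t\leq0.
\]
Hence $L=2\pi$ and $\cD_y=0$. Finally, $(f_y')^2=1-(1-f_y)^2$ shows that
$\arccos(1-f_y)$ is $1$-Lipschitz in $t$. Therefore $f_y\leq1-\cos t$, and
$\int f_y\dd\mu\leq2\pi$.
\end{proof}

\section{Barycentres and rigidity in the mass bound}
\label{sec:rigidity}

We now identify the cycles of least mass. We first place the cycle on a
distance sphere, then embed it in a Hilbert space, and finally bound the
dimension of its span. The middle step is an instance of Lytchak's
description of equality in the $\CAT(0)$ variance inequality
\cite[Proposition~1.4]{Lytchak}, applied in a cone. We include a direct
proof of the case we use.

\begin{proposition}
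\label{prop:rigidity}
Assume \eqref{eq:normalised} and $\bM(T)=s_m$. If $h>0$, then
$T=\iota_\#\partial\cur{B_R^\kappa}$ for an isometric embedding
$\iota\colon B_R^\kappa\to X$, where $R<D_\kappa/2$ and $\sn R=1$. If $h=0$,
then $T=\iota_\#\cur{\SSph^m}$ for an isometric embedding
$\iota\colon\SSph^m\to X$.
\end{proposition}

\begin{proof}
Let $\nu=\mu/s_m$, and define $\Phi$ and $\beta$ as in
Lemma~\ref{lem:variance}. By \eqref{eq:equality} and continuity, $\Phi\leq1$
on $K$. We first construct a complete $\CAT(1)$ space $\Sigma$ and a
continuous map $K\to\Sigma$, $x\mapsto\xi_x$, such that
\begin{equation}
 \int\cos\angle(\xi,\xi_x)\dd\nu(x)\leq0\quad(\xi\in\Sigma),\qquad
 1-\cos\angle(\xi_x,\xi_y)\leq f(x,y)\quad(x,y\in K).
 \label{eq:directions}
\end{equation}
Here $\angle$ is the distance of $\Sigma$, truncated at $\pi$. If $h=0$,
then $\kappa=1$ and we take $\Sigma=X$ and $\xi_x=x$. The first inequality is
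then $\Lambda_\xi(1)\geq0$, and the second is an identity.

Suppose that $h>0$. Then $\kappa<1$ and $0\leq\beta\leq1$, so
$\kappa\beta<1$. Lemma~\ref{lem:variance} gives a minimiser $o$ of $\Phi$
and shows that $\rho:=2\beta-\kappa\beta^2\leq1$. The function
$t\mapsto\sqrt{2t-\kappa t^2}$ has second derivative
$-(2t-\kappa t^2)^{-3/2}$, so it is strictly concave. Thus
$\Lambda_o(1)\geq0$ and Jensen's inequality yield
\[
 \sqrt{1-\kappa\rho}=1-\kappa\beta
 \leq h\int\sqrt{2f_o-\kappa f_o^2}\dd\nu\leq h\sqrt\rho.
\]
By \eqref{eq:normalised} this implies $\rho\geq1$. So $\rho=1$, equality
holds throughout, and $f_o=\beta$ on $K$. That is, every point of $K$ is at
distance $R$ from $o$, where $\sn R=1$ and $\cs R=h>0$. Let $\Sigma$ be the
completed space of directions at $o$, and let $\xi_x$ be the direction of
$[o,x]$. Since $o$ minimises $\Phi$, the first variation formula for
distance \cite[Corollary~II.3.6]{BH} gives the first inequality in
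\eqref{eq:directions}. The second follows from angle comparison and
\eqref{eq:cosine}, as the triangle $oxy$ has perimeter at most
$4R<2D_\kappa$.

In both cases, integrate the second inequality in \eqref{eq:directions} with
respect to $x$. The left-hand side has integral at least one, and the
right-hand side at most one. By continuity,
\begin{equation}
 \cos\angle(\xi_x,\xi_y)=1-f(x,y)\quad(x,y\in K),\qquad
 \int\cos\angle(\xi_y,\xi_x)\dd\nu(x)=0\quad(y\in K).
 \label{eq:angles}
\end{equation}

We claim that the kernel $1-f$ is positive semidefinite on $K$. In the cone
over $\Sigma$, write $\langle t\xi,t'\xi'\rangle=tt'\cos\angle(\xi,\xi')$,
and let $v+v'$ denote twice the midpoint of $v$ and $v'$. Two rays from the
vertex span a flat sector or a line. Moreover $-\langle\cdot,\xi\rangle$ is
the Busemann function of the ray through $\xi$, and so is convex. Hence
\begin{equation}
 |v+v'|^2=|v|^2+|v'|^2+2\langle v,v'\rangle,\qquad
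 \langle v+v',w\rangle\geq\langle v,w\rangle+\langle v',w\rangle.
 \label{eq:cone}
\end{equation}
Fix $x_1,\ldots,x_l\in K$, and let $B$ be the bilinear form on $\R^l$ with
matrix $\langle\xi_{x_i},\xi_{x_j}\rangle$. For $a\in[0,\infty)^l$ put
$v_a=a_1\xi_{x_1}+\dots+a_l\xi_{x_l}$, adding from left to right. By
\eqref{eq:cone},
\[
 \langle v_a,\xi_x\rangle\geq\sum_ia_i\langle\xi_{x_i},\xi_x\rangle
 \qquad(x\in K).
\]
The $\nu$-integral of the left-hand side is nonpositive by
\eqref{eq:directions}, and that of the right-hand side is zero by
\eqref{eq:angles}. So equality holds for every $x\in K$. Induction on the
number of summands now gives $|v_a|^2=B(a,a)$, and \eqref{eq:cone} gives
$\langle v_a,v_{a'}\rangle\geq B(a,a')$. Therefore
\[
 B(a-a',a-a')\geq|v_a|^2+|v_{a'}|^2-2\langle v_a,v_{a'}\rangle\geq0.
\]
Every vector of $\R^l$ has the form $a-a'$, so the claim follows.

There is thus a map $e$ from $K$ to the unit sphere of a separable Hilbert
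space with $\langle e(x),e(y)\rangle=1-f(x,y)$. Since
$|e(x)-e(y)|^2=2f(x,y)$, this map is Lipschitz and injective, has closed
image, and preserves distances to first order. Each $e\circ\varphi_i$ is
differentiable almost everywhere. At almost every $x$ its differential is an
isometry from $(\R^m,g)$ onto an $m$-plane $\Pi_x\perp e(x)$, and
$|\nabla f_y|(x)$ is the length of the projection of $e(y)$ to $\Pi_x$.
Choose a countable dense set of points $y\in K$ satisfying
\eqref{eq:equality}. We can then fix one such $x$ at which
\[
 |\nabla f_y|^2(x)=1-\langle e(x),e(y)\rangle^2
\]
for all these $y$. This says that $e(y)\in\Pi_x\oplus\R e(x)$. Hence $e(K)$
lies in the unit sphere $\SSph^m$ of this $(m+1)$-dimensional space. By
\eqref{eq:massformula}, the cycle $e_\#T$ has mass $s_m$. The constancy
theorem gives $e_\#T=\cur{\SSph^m}$ for a suitable orientation, and
$e(K)=\SSph^m$.

If $h=0$, then $e$ is an isometry from $(K,\min\{d,\pi\})$ onto $\SSph^m$.
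Pairs at distance less than $\pi$ are dense in $\SSph^m\times\SSph^m$, so
$d\leq\pi$ on $K$, and we take $\iota=e^{-1}$.

If $h>0$, let $\iota$ send the point of $B_R^\kappa$ with polar coordinates
$(t,e(x))$ to the point of $[o,x]$ at distance $t$ from $o$. For points of
$[o,x]$ and $[o,y]$ other than $o$, the comparison angle at $o$ lies between
$\angle(\xi_x,\xi_y)$ and the comparison angle of $x$ and $y$. By
\eqref{eq:angles} and \eqref{eq:cosine}, both bounds equal the angle between
$e(x)$ and $e(y)$. So $\iota$ is an isometric embedding, and
$\iota_\#\partial\cur{B_R^\kappa}=T$.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}
\label{sec:proof}

We drop the normalisation \eqref{eq:normalised}. By Lemma~\ref{lem:square}
and Proposition~\ref{prop:mass}, a nonzero $m$-cycle $Z$ with mean curvature
at most $h$ satisfies
\begin{equation}
 h^2+\kappa\geq\bigl(s_m/\bM(Z)\bigr)^{2/m}.
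 \label{eq:massbound}
\end{equation}
For a cycle $Z$ with $\bM(Z)=P_\kappa(\rho)$, $0\leq\rho\leq D_\kappa/2$,
put $\Psi(Z)=V_\kappa(\rho)$. The next lemma converts a variational
inequality for $\Psi$ into a mean curvature bound.

\begin{lemma}
\label{lem:profile}
Let $Z$ be a cycle with $\bM(Z)=P_\kappa(\rho)$, $0<\rho\leq D_\kappa/2$,
and let $\lambda>0$. Suppose that
\[
 \Psi(Z)\leq\Psi(Z+\partial S)+\lambda\bM(S)
\]
for every $S\in\bI_{m+1}(X)$ with $\bM(Z+\partial S)<\bM(Z)$. Then $Z$ has
mean curvature at most $\lambda\cs\rho/\sn\rho$.
\end{lemma}

\begin{proof}
The model profile $I=P_\kappa\circ V_\kappa^{-1}$ is increasing on
$[0,V_\kappa(\rho)]$, with derivative $m\cs\rho/\sn\rho$ at the right
endpoint. If $S$ decreases the mass and $\bM(S)$ is small, then
\[
 \bM(Z+\partial S)\geq I\bigl(V_\kappa(\rho)-\lambda\bM(S)\bigr)
 =\bM(Z)-m\lambda\frac{\cs\rho}{\sn\rho}\bM(S)+o(\bM(S)).
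\]
For all other $S$, Definition~\ref{def:mean} is trivially satisfied.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\cZ$ be the set of integral $m$-cycles $Z$ with $\bM(Z)\leq\bM(T)$ and
$\Fill(Z-T)<\infty$. On this set $\Fill(Z-Z')$ is a metric. Convergence in
it implies weak convergence, so $\bM$ and $\Psi$ are lower semicontinuous.

As in \cite{Lytchak}, the space $\cZ$ is complete. Indeed, a Cauchy sequence
has a subsequence with $Z_{j+1}-Z_j=\partial S_j$ and
$\sum_j\bM(S_j)<\infty$. The partial sums of $S=\sum_jS_j$ have boundary
mass at most $2\bM(T)$. By the closure and boundary rectifiability theorems
\cite[Theorems~8.5 and~8.6]{AK}, $S$ and $\partial S$ are integral. The
sequence converges to $Z_1+\partial S\in\cZ$.

Fix $0<\lambda<1$. Since $\Psi\geq0$, Ekeland's variational principle
\cite{Ekeland} gives $Z\in\cZ$ with
\[
 \Fill(Z-T)\leq\frac{\Psi(T)}\lambda,\qquad
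 \Psi(Z)\leq\Psi(Z')+\lambda\Fill(Z-Z')\quad(Z'\in\cZ).
\]
Suppose that $Z\neq0$, and write $\bM(Z)=P_\kappa(\rho)$ with
$0<\rho\leq R$. Lemma~\ref{lem:profile} and \eqref{eq:massbound} give
\[
 \lambda^2\frac{\cs^2\rho}{\sn^2\rho}+\kappa\geq\frac1{\sn^2\rho}
 =\frac{\cs^2\rho}{\sn^2\rho}+\kappa.
\]
This is impossible, since $\lambda<1$ and $\cs\rho>0$. Hence $Z=0$, and
letting $\lambda\uparrow1$ proves \eqref{eq:main}.

Now suppose that $\Fill(T)\geq V_\kappa(R)$. If
$\bM(T+\partial S)<\bM(T)$, we apply \eqref{eq:main} to $T+\partial S$ and
obtain
\begin{equation}
 \Psi(T)\leq\Fill(T)\leq\Fill(T+\partial S)+\bM(S)
 \leq\Psi(T+\partial S)+\bM(S).
 \label{eq:extremal}
\end{equation}
By Lemma~\ref{lem:profile}, $T$ has mean curvature at most
$h=\cs R/\sn R>0$, and equality holds in \eqref{eq:massbound}. After
rescaling, Proposition~\ref{prop:rigidity} gives
$T=\iota_\#\partial\cur{B_R^\kappa}$. In this case
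$\iota_\#\cur{B_R^\kappa}$ is a filling of mass $V_\kappa(R)$. In every other
case $\Fill(T)<V_\kappa(R)$, so the required filling always exists.

Conversely, let $T=\iota_\#\partial\cur{B_R^\kappa}$. The image of $\iota$
is closed and convex, and it is a $1$-Lipschitz retract of $X$. For
$\kappa\leq0$ we use the nearest-point projection. For $\kappa>0$ we rescale
and use the theorem of Lytchak and Petrunin \cite{LP}: a closed convex
subset of a complete $\CAT(1)$ length space, lying within distance $\pi/2$
of one of its points, is a $1$-Lipschitz retract. If $X$ is not a length
space, we apply this to the path component of the ball with its length
metric, which agrees with $d$ at distances below $\pi$, and send the other
components to a point. The retraction takes any filling of $T$ to a filling
of $\partial\cur{B_R^\kappa}$ in $B_R^\kappa$ of no greater mass. By the
constancy theorem the latter is $\cur{B_R^\kappa}$. Thus
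$\Fill(T)=V_\kappa(R)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:endpoint}]
Suppose that $\Fill(T)\geq s_{m+1}/2=V_1(\pi/2)$. By Theorem~\ref{thm:main},
$\bM(T)=s_m$. The chain of inequalities \eqref{eq:extremal} remains valid,
since it uses \eqref{eq:main} only for cycles of smaller mass.
Lemma~\ref{lem:profile} with $\rho=\pi/2$ shows that $T$ has mean curvature
at most zero, and Proposition~\ref{prop:rigidity} applies.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:spherical}]
The manifold is compact and has curvature at most one, and points at
distance less than $\pi$ are joined by a unique minimising geodesic. It is
therefore $\CAT(1)$ \cite[Chapter~II.4]{BH}. The cycle $T=\partial\cur E$
has mass $\Per_g(E)$. By the constancy theorem its fillings are
$\cur E-j\cur M$ with $j\in\mathbb Z$, so
\[
 \Fill(T)=\min\{\Vol_g(E),\Vol_g(M\setminus E)\}\geq V_1(R).
\]
If $\Per_g(E)<P_1(R)$, then Theorem~\ref{thm:main} with $m=n-1$ gives
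$\Fill(T)<V_1(R)$, a contradiction.
\end{proof}

\end{document}
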